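# Two-Sided Scalar Bounds for the Permeability of Arbitrary Porous Media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Stokes permeability of every periodic or stationary random porous medium is comparable to the effective conductivity of an explicit scalar problem in the same pore space. The local conductivity is the square of a pore size defined through Newtonian capacity. The solid phase may be any closed set, and the constants depend only on the dimension. The estimate also holds for the dynamic permeability, uniformly in the frequency. It yields general bounds of Katz–Thompson and Johnson–Koplik–Schwartz type, and it shows that a bi-Lipschitz deformation of a periodic medium changes the permeability by a bounded factor.

## 1. Introduction

The permeability of a porous medium is defined by a Stokes system in the pore space, while its electrical conductivity is defined by a scalar equation. Estimating the first from the second is an old aim of the subject. Katz and Thompson [15] proposed multiplying the conductivity by the square of a critical pore diameter. Johnson, Koplik and Schwartz [14] used a length weighted by the electric field, and the same length enters the model of dynamic permeability in [13]. These formulas are successful for many materials, but they are approximations.

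Rigorous relations came soon afterwards. Variational bounds were developed in [18], and Torquato [19] bounded the permeability from above by a diffusive trapping problem. Avellaneda and Torquato [4] found an exact relation to the conductivity, with a length defined by Stokes eigenfunctions, and deduced further upper bounds. An upper bound by trapping cannot be reversed, since closed pores contribute to trapping and carry no flow. Homogenization theory provides precise results under geometric hypotheses on the solid [1, 5], or for particular dilute shapes such as spheres [11] and thin trusses [9].

The difficulty in a general lower bound is that an electric current may slip along the solid, whereas a Stokes velocity must vanish there. When the solid is thick at every scale, a current can be smoothed on Whitney cubes. This is how the divergence equation is related to Poincaré inequalities weighted by the distance to the boundary [8, 12]. For fine grains or thin fibres the distance is the wrong length, and the smoothing must extend over regions that contain solid.

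Is there one scalar problem that bounds the permeability from both sides for all microstructures? To our knowledge this question has remained open. We answer it with the weight

$$
\rho(x):=\int_0^\infty \operatorname{cap}\big(M\cap\bar B(x,r)\big)\,\frac{dr}{r^{d}},\tag{1.1}
$$

where $M\subset\mathbb R^d$ is the solid phase. The length $1/\rho$ plays the role of the pore size. Our results are the following.

- The permeability is comparable to the effective conductivity of the pore space with coefficient $\rho^{-2}$. No regularity, connectivity, separation or mixing assumption is made.
- At Laplace frequency $\lambda$, the same holds with coefficient $(\rho^2+\lambda)^{-1}$ and constants independent of $\lambda$.
- We deduce lower and upper bounds in terms of ordinary electrical conduction, and stability under bi-Lipschitz deformations.

The constants are not optimized, so the result determines the order of magnitude of the permeability and not its value. The lower bound rests on test fields of the form "bubble times gradient", familiar from the MINI element [3]. Our bubble is a power of a Dirichlet eigenfunction, and we estimate the fields with the Alt–Caffarelli–Friedman formula [2]. The upper bound uses a Hardy inequality. Hardy inequalities with capacitary weights on arbitrary open sets were recently obtained in [7, 10]. We claim no novelty for that step, and prove the version we need by Wannebo's method [20].

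Section 2 defines the two cell problems. Section 3 constructs the test fields, and Section 4 proves the comparison. Applications follow in Section 5 and concluding remarks in Section 6. Appendix A contains the potential theory.

## 2. Preliminaries

### 2.1. Notation

Let $d\ge3$; planar media are covered by Remark 2.1. We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on $d$, and $A\simeq B$ if also $B\lesssim A$. For a vector field, $(\operatorname{curl}u)_{ij}:=\partial_iu_j-\partial_ju_i$.

For a compact set $E$, let $\operatorname{cap}(E)$ be its Newtonian capacity and $\mu_E$ its equilibrium measure, of mass $\operatorname{cap}(E)$. The potential $\varphi_E=c_d|\cdot|^{2-d}*\mu_E$ satisfies $0\le\varphi_E\le1$, equals $1$ quasi-everywhere on $E$, and is harmonic off $E$. Moreover $\mu_E(\bar B)\le\operatorname{cap}(E\cap\bar B)$ for every ball $B$.

Let $M$ be closed and $\Omega:=\mathbb R^d\setminus M$. For $k\in\mathbb Z$ put

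$$
r_k:=2^{-k},\qquad \theta_k(x):=r_k^{2-d}\operatorname{cap}\big(M\cap\bar B(x,r_k)\big),\qquad S_k:=\sum_{j\ge k}\theta_j .
$$

Sums over small scales are locally finite in $\Omega$. Monotonicity of capacity gives

$$
\theta_k\lesssim1,\qquad \theta_k(y)\le2^{i(d-2)}\theta_{k-i}(x)\quad\text{if }|x-y|\le(2^i-1)r_k .\tag{2.1}
$$

Fix $0\le\eta\in C_c^\infty(B(0,\frac12))$ with integral one. Set $\eta_k:=r_k^{-d}\eta(\cdot/r_k)$ and $t_k:=\eta_k*\theta_k$. By (2.1),

$$
\theta_{k+1}\lesssim t_k,\qquad t_k+r_k|\nabla t_k|\lesssim\theta_{k-1},\qquad \rho\simeq\sum_k\frac{\theta_k}{r_k}\simeq\sum_k\frac{t_k}{r_k}.\tag{2.2}
$$

For $c>0$ we have $c\theta_ke^{-cS_k}\le e^{-cS_{k+1}}-e^{-cS_k}$, and therefore

$$
\sum_k\theta_ke^{-cS_k}\le1/c\quad\text{in }\Omega.\tag{2.3}
$$

### 2.2. Stationary porous media

Let $(\tau_y)_{y\in\mathbb R^d}$ be a jointly measurable, measure-preserving action on a probability space. A *stationary medium* is a random closed set with $M(\tau_y\omega)=M(\omega)-y$. A periodic medium is the case where the probability space is a torus.

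A measurable field is stationary if $f(x+y,\omega)=f(x,\tau_y\omega)$, and $\mathbb E[f]$ denotes the expectation of $f(0,\cdot)$. The fields $\rho,\theta_k,t_k$ are stationary. If $\Phi\ge0$ satisfies $\Phi(x+y,z+y,\omega)=\Phi(x,z,\tau_y\omega)$, Fubini's theorem gives

$$
\mathbb E\int\Phi(0,z)\,dz=\mathbb E\int\Phi(x,0)\,dx.\tag{2.4}
$$

Given $\xi\in\mathbb R^d$ and $\lambda\ge0$, the Stokes cell problem at unit viscosity is

$$
\lambda u-\Delta u+\nabla p=\xi,\quad\operatorname{div}u=0\ \text{ in }\Omega,\qquad u=0\ \text{ on }M.
$$

The permeability tensor is defined by $\mathbf K(\lambda)\xi=\mathbb E[u]$. The case $\lambda=0$ is the static permeability of Darcy's law.

### 2.3. Weak forms

Let $\mathcal H$ be the Hilbert space of stationary vector fields $u$ with $\mathbb E[|u|^2+|\nabla u|^2]<\infty$ such that, almost surely, $\zeta u\in H_0^1(\Omega)$ for all $\zeta\in C_c^\infty(\mathbb R^d)$. Put

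$$
\mathcal V:=\{u\in\mathcal H:\operatorname{div}u=0\},\qquad a_\lambda(u,v):=\mathbb E[\nabla u:\nabla v+\lambda u\cdot v].
$$

The quadratic form of $\mathbf K(\lambda)$ is

$$
k_\xi(\lambda):=\sup_{u\in\mathcal V}\big(2\,\mathbb E[\xi\cdot u]-a_\lambda(u,u)\big).\tag{2.5}
$$

Exchanging two suprema shows that $k_\xi(0)=\lim_{\lambda\downarrow0}k_\xi(\lambda)\in[0,\infty]$.

Let $\mathcal P$ consist of the stationary scalar fields $\gamma$ on $\Omega$ with $\gamma\in H^1_{\rm loc}(\Omega)$ almost surely and $\mathbb E[1_\Omega\gamma^2]<\infty$. For a bounded stationary coefficient $b\ge0$, the effective conductivity with insulating solid is

$$
\Sigma_\xi[b]:=\inf_{\gamma\in\mathcal P}\mathbb E\big[1_\Omega\,b\,|\xi+\nabla\gamma|^2\big].
$$

The scalar quantity to be compared with (2.5) is

$$
\sigma_\xi(\lambda):=\Sigma_\xi\big[(\rho^2+\lambda)^{-1}\big]\quad(\lambda>0),\qquad\sigma_\xi(0):=\lim_{\lambda\downarrow0}\sigma_\xi(\lambda).\tag{2.6}
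$$

If $\rho$ is bounded away from zero, as in every periodic medium whose solid has positive capacity, then $\sigma_\xi(0)=\Sigma_\xi[\rho^{-2}]$.

**Remark 2.1 (Planar media).** Identify a planar medium with the cylinder $M\times\mathbb R\subset\mathbb R^3$, and let vertical translations act trivially. Stationary fields are then independent of $x_3$. For horizontal $\xi$, (2.5) and (2.6) are the planar problems, with $\rho$ computed from the cylinder.

## 3. Bubble-weighted test fields

This section is deterministic. We consider a scalar $h$, a matrix field $W$ and a vector field $Y$, all in $L^2_{\rm loc}(\mathbb R^d)$, such that

$$
-\int h\operatorname{div}\phi=\int\big(W:\operatorname{curl}\phi+Y\cdot\phi\big)\qquad\forall\,\phi\in C_c^\infty(\Omega;\mathbb R^d).\tag{3.1}
$$

We shall control the oscillation of $h$ wherever the solid has small capacity.

### 3.1. The bubble function and the test fields

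Let $Q:=(-1,1)^d$. Its first two Dirichlet eigenvalues are $d\pi^2/4$ and $\Lambda_*:=(d+3)\pi^2/4$. Let $D\Subset Q\cap\Omega$ be a smooth domain whose first Dirichlet eigenvalue satisfies

$$
\Lambda\le(d+1)\pi^2/4.\tag{3.2}
$$

Let $s>0$ be its first eigenfunction, with $\max s=1$. Set

$$
\alpha:=\frac1{2d},\qquad m:=1+2\alpha,\qquad\psi:=s^m,\qquad\mu:=m\Lambda,\qquad V:=m(m-1)\frac{|\nabla s|^2}{s^2}.
$$

Then $V\ge0$, $\Delta\psi=(V-\mu)\psi$, and

$$
\mu/\Lambda_*\le(d+2+1/d)/(d+3)<1.
$$

By Hopf's lemma and the classical Hardy inequality in $D$, the operator $H:=-\Delta+V$ has form domain $H_0^1(D)$. The function $\psi$ is an eigenfunction with eigenvalue $\mu$. By the min–max principle, the second eigenvalue of $H$ is at least $\Lambda_*$. Hence

$$
\big(F,F-\mu H^{-1}F\big)_{L^2(D)}\gtrsim\|F\|_{L^2(D)}^2\qquad\text{for all }F\perp\psi.\tag{3.3}
$$

For bounded $F\in C^\infty(D)$, extended by zero, define

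$$
X:=H^{-1}F,\qquad u:=X\nabla\psi-\psi\nabla X=-\psi^2\nabla(X/\psi),\qquad J:=|\cdot|^{1-d}*|F|.
$$

The field $u$ is smooth in $D$, and direct differentiation gives

$$
\operatorname{div}u=\psi(F-\mu X),\qquad(\operatorname{curl}u)_{ij}=\frac2\psi\big(u_j\partial_i\psi-u_i\partial_j\psi\big).\tag{3.4}
$$

**Lemma 3.1 (Pointwise bound).** *In $D$ we have $|u|\lesssim\psi^{1/2}J$.*

*Proof.* Fix $x\in D$. First let $F\ge0$ be bounded, measurable and supported in $\{R\le|y-x|\le2R\}$, where $R\le2\sqrt d$. The maximum principle gives $0\le X\le(-\Delta_D)^{-1}F$. Thus $X$ vanishes continuously on $\partial D$, and

$$
X\le\beta:=CR^{2-d}\int F\qquad\text{in }D\cap B(x,R/2).
$$

Put $\kappa:=X(x)/\psi(x)\le\beta/\psi(x)$, and define a function of $d+1$ variables by

$$
v(y,t):=X(y)-\kappa\,\psi(y)\cosh(\sqrt\mu\,t).
$$

For $y\in D\cap B(x,R/2)$ it satisfies $\Delta_{y,t}v=Vv$. Extend it by zero for $y\notin D$. Its positive and negative parts are continuous, and each is subharmonic where it is positive. They are therefore subharmonic in the ball of radius $R/2$ about $(x,0)$.

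In this ball $v^+\le\beta$ and $v^-\lesssim\beta/\psi(x)$. Also $v(x,0)=0$. Theorem A.1 yields

$$
|\nabla X(x)-\kappa\nabla\psi(x)|^2\lesssim R^{-2}\beta^2/\psi(x).
$$

Multiplying by $\psi(x)^2$ gives $|u(x)|\lesssim\psi(x)^{1/2}R^{1-d}\int F\lesssim\psi(x)^{1/2}J(x)$.

For general $F$, split $F^+$ and $F^-$ over dyadic annuli about $x$ and add the estimates. The contribution of $F1_{B(x,\varepsilon)}$ to $u(x)$ tends to zero with $\varepsilon$, by interior $W^{2,p}$ estimates with $p>d$. ∎

**Lemma 3.2 (Weighted bound).** *We have*

$$
\int_Ds^{-\alpha}\big(|u|^2+|\operatorname{curl}u|^2\big)\lesssim\int_DF^2 .
$$

*Proof.* The function $J$ is bounded. The inequalities of Young and Plancherel give $\|J\|_{H^1(Q)}\lesssim\|F\|_{L^2}$. By Lemma 3.1 and (3.4),

$$
s^{-\alpha}|u|^2\lesssim J^2,\qquad s^{-\alpha}|\operatorname{curl}u|^2\lesssim s^{m-2-\alpha}|\nabla s|^2J^2=s^{\alpha-1}|\nabla s|^2J^2 .
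$$

Test $-\Delta s=\Lambda s$ with $((s+\varepsilon)^\alpha-\varepsilon^\alpha)J^2$, where $0<\varepsilon\le1$. This gives

$$
\alpha\int_D(s+\varepsilon)^{\alpha-1}|\nabla s|^2J^2\le\Lambda\int_DJ^2+2\int_Ds^\alpha J\,|\nabla J|\,|\nabla s| .
$$

Since $s^\alpha\lesssim(s+\varepsilon)^{(\alpha-1)/2}$, Young's inequality bounds the left side by $C\|J\|_{H^1(Q)}^2$. Let $\varepsilon\to0$. ∎

**Lemma 3.3 (Weighted pressure estimate).** *If (3.1) and (3.2) hold and $c:=\int_D\psi^2h/\int_D\psi^2$, then*

$$
\int_Ds^{2m}|h-c|^2\lesssim\int_Ds^\alpha\big(|W|^2+|Y|^2\big).
$$

*Proof.* Let $F\in C^\infty(D)$ be bounded and orthogonal to $\psi$. Lemma 3.1 bounds $|u|$ by a multiple of $\operatorname{dist}(\cdot,\partial D)^{m/2}$, with a constant that may depend on $D$ and $F$. Since $m>1$, we get $u/\operatorname{dist}(\cdot,\partial D)\in L^2(D)$. Cutting off near $\partial D$ therefore produces fields in $C_c^\infty(D)$ that converge to $u$ in $L^2$ together with their divergence and curl. Hence (3.1) holds with $\phi=u$.

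Both $F$ and $X$ are orthogonal to $\psi$, so $\int_D\operatorname{div}u=0$. With $F_*:=\psi(h-c)$, (3.4) and Lemma 3.2 give

$$
\big|(F_*,F-\mu H^{-1}F)\big|=\Big|\int_Dh\operatorname{div}u\Big|\lesssim\|F\|_{L^2}\Big(\int_Ds^\alpha\big(|W|^2+|Y|^2\big)\Big)^{1/2}.
$$

By density, the resulting bound extends to all $F\perp\psi$ in $L^2(D)$. Take $F=F_*$ and use (3.3). ∎

### 3.2. A local pressure estimate

We now express Lemma 3.3 in terms of capacity.

**Theorem 3.4.** *There are $N\in\mathbb N$ and $\delta_0,c_0>0$, depending only on $d$, with the following property. Let (3.1) hold, and let*

$$
G\subset\{x\in\Omega\cap B(z,r_{k+N}):S_k(x)\le\delta_0\}
$$

*have positive measure. If $h_G$ is the mean of $h$ over $G$, then*

$$
\int_G|h-h_G|^2\lesssim\int_{\Omega\cap B(z,r_k)}e^{-c_0S_k}\big(|W|^2+r_k^2|Y|^2\big).
$$

*Proof.* Choose $N$ with $2^{N-1}\ge\sqrt d+1$. After a translation and a dyadic dilation, $z=0$ and $k=1-N$. Thus $G\subset B(0,\frac12)$, and $\bar Q\subset B(x,r_k)$ for every $x\in B(0,\frac12)$.

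Put $E:=M\cap\bar Q$. For $x\in G$,

$$
\operatorname{cap}(E)\lesssim\theta_k(x)\le\delta_0,\qquad\varphi_E(x)\lesssim\sum_{j\ge k}r_j^{2-d}\mu_E(\bar B(x,r_j))\le S_k(x)\le\delta_0 .
$$

For small $\delta_0$, Lemma A.3 applies. It provides smooth domains satisfying (3.2) whose eigenfunctions $s_i$ obey

$$
\int s_i\gtrsim1,\qquad\liminf_is_i\gtrsim1\ \text{ on }G,\qquad s_i\lesssim e^{-c_1S_0}\lesssim e^{-c_1S_k}.
$$

The first bound shows that the constants $c^{(i)}$ in Lemma 3.3 are bounded. Pass to a subsequence with $c^{(i)}\to c$. Fatou's lemma gives the claim with $c$ in place of $h_G$ and with $c_0=\alpha c_1$. Replacing $c$ by $h_G$ can only decrease the left side. ∎

## 4. Comparison of the two cell problems

Fix $\xi\in\mathbb R^d$ and $\lambda>0$. The comparison reduces to two statements.

1. *Hardy inequality.* Every $u\in\mathcal H$ satisfies
$$
\mathbb E[1_\Omega\rho^2|u|^2]\lesssim\mathbb E[|\nabla u|^2].\tag{C-1}
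$$

2. *Replacement of the pressure by a potential.* If a stationary, square integrable $q$ and a field $U\in\mathcal H$ satisfy
$$
a_\lambda(U,u)=\mathbb E[\xi\cdot u-q\operatorname{div}u]\qquad\forall\,u\in\mathcal H,\tag{4.1}
$$
then
$$
\sigma_\xi(\lambda)\lesssim a_\lambda(U,U).\tag{C-2}
$$

The first gives the upper bound for the permeability, and the second gives the lower bound.

### 4.1. The Hardy inequality

**Theorem 4.1.** *For every closed set $M$ and every $u\in H_0^1(\Omega)$,*

$$
\int_\Omega\rho^2u^2\lesssim\int_\Omega|\nabla u|^2 .
$$

*Consequently (C-1) holds.*

*Proof.* We may assume $u\in C_c^\infty(\Omega)$. Fix $k_0\in\mathbb Z$, and let $b_{k_0}:=1$ and $b_k:=t_k$ for $k>k_0$. Define

$$
A_k:=\sum_{j=k_0}^k\frac{b_j}{r_j},\qquad P_k:=\sum_{j=k_0}^kb_j,\qquad w_k:=A_ke^{\varepsilon P_k}.
$$

Here $\varepsilon>0$ is small, and the implied constants below do not depend on $\varepsilon$ or $k_0$. Let $A$ and $P$ be the limits of $A_k$ and $P_k$ in $\Omega$. By (2.1) and (2.2),

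$$
\rho+|\nabla P|\lesssim A,\qquad A_k+|\nabla P_k|\lesssim r_k^{-1},\qquad w_k(y)\simeq w_k(x)\quad\text{if }|x-y|\le4r_k .
$$

For the last relation, use $t_j(y)\lesssim t_{j-4}(x)$ for $j\le k$; the terms with $j\le k_0+4$ are controlled by $b_{k_0}/r_{k_0}$.

Telescoping $A_k^2e^{\varepsilon P_k}$ gives

$$
A^2e^{\varepsilon P}\lesssim r_{k_0}^{-2}+\sum_{k>k_0}\frac{b_k}{r_k}w_k.\tag{4.2}
$$

Let $v\in C_c^\infty(\Omega)$ and $k>k_0$. Average over balls of radius $r_k$, and apply Theorem A.2 on the concentric balls of radius $4r_k$. This gives

$$
\int b_kw_kv^2\lesssim r_k^{-d}\int w_k(x)\,\theta_{k-2}(x)\int_{B(x,4r_k)}v^2\,dy\,dx\lesssim r_k^2\int w_k|\nabla v|^2.\tag{4.3}
$$

If $\varepsilon$ is so small that $e^{\varepsilon b_k}\le3/2$ for all $k$, then

$$
\sum_{k\ge k_0}r_kw_k=\sum_{j\ge k_0}b_j\sum_{k\ge j}2^{j-k}e^{\varepsilon P_k}\lesssim\sum_{j\ge k_0}b_je^{\varepsilon P_j}\lesssim\varepsilon^{-1}e^{\varepsilon P}.\tag{4.4}
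$$

Apply (4.2)–(4.4) to $v=ue^{-\varepsilon P/2}$. We obtain

$$
\int A^2u^2\lesssim r_{k_0}^{-2}\int u^2+\varepsilon^{-1}\int|\nabla u|^2+\varepsilon\int A^2u^2 .
$$

Fix $\varepsilon=\varepsilon(d)$ to absorb the last term, and let $k_0\to-\infty$.

For $u\in\mathcal H$, apply the inequality to $\zeta(\cdot/R)u$ with a fixed nonzero $\zeta\in C_c^\infty(\mathbb R^d)$. Taking expectations, dividing by $R^d$ and letting $R\to\infty$ gives (C-1). ∎

### 4.2. Replacement of the pressure by a potential

**Theorem 4.2.** *Equation (4.1) implies (C-2).*

*Proof.* *Step 1: the equation for a single realization.* Let $\phi\in C_c^\infty(\mathbb R^d;\mathbb R^d)$, and let $\mathcal A$ be an event on which $\operatorname{supp}\phi\subset\Omega$. The field

$$
u(x,\omega):=\int1_{\mathcal A}(\tau_y\omega)\,\phi(x-y)\,dy
$$

belongs to $\mathcal H$. Insert it in (4.1) and use (2.4). Varying $\mathcal A$, and letting $\phi$ range over a suitable countable family, we find that almost surely

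$$
\int(\nabla U:\nabla\phi+\lambda U\cdot\phi)=-\int(\xi\cdot x+q)\operatorname{div}\phi\qquad\forall\,\phi\in C_c^\infty(\Omega;\mathbb R^d).
$$

Now

$$
\int\nabla U:\nabla\phi=\int\Big(\operatorname{div}U\operatorname{div}\phi+\tfrac12\operatorname{curl}U:\operatorname{curl}\phi\Big).
$$

Hence (3.1) holds with

$$
h:=\xi\cdot x+q+\operatorname{div}U,\qquad W:=\tfrac12\operatorname{curl}U,\qquad Y:=\lambda U .
$$

The stationary field $\mathcal E:=|W|^2+\lambda|U|^2$ satisfies $\mathbb E[\mathcal E]\lesssim a_\lambda(U,U)$.

*Step 2: a partition of unity over scales.* On $\Omega$ define

$$
\rho_\lambda:=\rho+\sqrt\lambda,\qquad\vartheta_k:=\theta_k+\sqrt\lambda\,r_k,\qquad T_k:=\sum_{j\ge k}\big(t_j+\sqrt\lambda\,r_j\big).
$$

The functions $T_k$ are smooth and decrease in $k$. Locally uniformly, they tend to $0$ as $k\to\infty$ and to $\infty$ as $k\to-\infty$. By (2.2),

$$
S_{k+1}\lesssim T_k\lesssim r_k\rho_\lambda,\qquad|\nabla T_k|\lesssim\rho .
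$$

Choose $\delta=\delta(d)\le\frac12$ so that $S_{k+2}\le\delta_0$ on the open set

$$
O_k:=\{x\in\Omega:T_{k+1}(x)<2\delta\}.
$$

This set is empty unless $\sqrt\lambda\,r_k\le1$, and from now on all sums are restricted to such $k$.

If $k_1$ is the least index with $x\in O_{k_1}$, then $\sum_{k\ge k_1}\theta_{k-1}(x)\le C+S_{k_1+2}(x)$. Therefore

$$
\sum_k\vartheta_{k-1}1_{O_k}\lesssim1.\tag{4.5}
$$

Take a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,\delta/2]$ and $\chi=0$ on $[\delta,\infty)$. The functions

$$
\chi_k:=\chi(T_{k+1})-\chi(T_k)
$$

form a locally finite partition of unity in $\Omega$. On the support of $\chi_k$ in $\Omega$ we have $T_{k+1}\le\delta$ and $T_k\ge\delta/2$. In particular this support lies in $O_k$, and $r_k\rho_\lambda\gtrsim1$ there. Moreover,

$$
\nabla\chi_k=\big(\chi'(T_{k+1})-\chi'(T_k)\big)\nabla T_{k+1}-\chi'(T_k)\nabla t_k .
$$

Since $T_k-T_{k+1}\lesssim\vartheta_{k-1}$, we conclude that

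$$
\chi_k+\frac{|\nabla\chi_k|+\chi_k/r_k}{\rho_\lambda}\lesssim\vartheta_{k-1}1_{O_k}.\tag{4.6}
$$

*Step 3: the potential.* Put $R_k:=r_{k+N+2}$ and $G_{k,z}:=O_k\cap B(z,R_k)$. When this open set is nonempty, let $c_{k,z}$ be the mean of $h$ over it; this mean is continuous in $z$. For $x\in O_k$ define

$$
h_k(x):=\int\eta_{k+N+2}(x-z)\,c_{k,z}\,dz,\qquad\mathcal D_k(x):=r_k^{-d}\int_{B(x,R_k/2)}|h(x)-c_{k,z}|^2\,dz .
$$

Then $h_k$ is smooth in $O_k$, and

$$
|h_k-h|^2+r_k^2|\nabla h_k|^2\lesssim\mathcal D_k.
$$

Set $g:=\sum_k\chi_kh_k\in C^\infty(\Omega)$. Because $\sum_k\chi_k=1$,

$$
g-h=\sum_k\chi_k(h_k-h),\qquad\nabla g=\sum_k\big((h_k-h)\nabla\chi_k+\chi_k\nabla h_k\big).
$$

The Cauchy–Schwarz inequality, with (4.5) and (4.6), gives

$$
|g-h|^2+\frac{|\nabla g|^2}{\rho_\lambda^2}\lesssim\sum_k\vartheta_{k-1}1_{O_k}\mathcal D_k.\tag{4.7}
$$

The construction commutes with translations and with adding a constant to $h$. Hence $\gamma:=g-\xi\cdot x$ is stationary, and so are all terms in (4.7).

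*Step 4: summation over scales.* Apply in turn (2.4), Theorem 3.4 with index $k+2$, and (2.4) again. Using also (2.1) and $r_k^2|Y|^2\le\lambda|U|^2$, we obtain

$$
\begin{aligned}
\mathbb E[\vartheta_{k-1}1_{O_k}\mathcal D_k]
&\lesssim r_k^{-d}\,\mathbb E\Big[\vartheta_{k-2}(0)\int_{G_{k,0}}|h-c_{k,0}|^2\Big]\\
&\lesssim r_k^{-d}\,\mathbb E\Big[\vartheta_{k-2}(0)\int_{\Omega\cap B(0,r_{k+2})}e^{-c_0S_{k+2}}\mathcal E\Big]\\
&\lesssim\mathbb E\big[1_\Omega\,\vartheta_{k-3}\,e^{-c_0S_{k+2}}\mathcal E\big].
\end{aligned}
$$

We have $S_{k-3}-S_{k+2}\lesssim1$. Thus (2.3) and the restriction $\sqrt\lambda\,r_k\le1$ give

$$
\sum_k\vartheta_{k-3}e^{-c_0S_{k+2}}\lesssim1\quad\text{in }\Omega.
$$

Together with (4.7), this proves

$$
\mathbb E\Big[1_\Omega\Big(|g-h|^2+\frac{|\xi+\nabla\gamma|^2}{\rho^2+\lambda}\Big)\Big]\lesssim a_\lambda(U,U).
$$

Finally, $\gamma=(g-h)+q+\operatorname{div}U$ is square integrable. So $\gamma\in\mathcal P$, and (C-2) follows. ∎

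### 4.3. The two-sided estimate

**Theorem 4.3.** *There is $C=C(d)$ such that, for every stationary medium, every $\xi\in\mathbb R^d$ and every $\lambda\ge0$,*

$$
C^{-1}\sigma_\xi(\lambda)\le k_\xi(\lambda)\le C\,\sigma_\xi(\lambda).
$$

*For $\lambda=0$ the inequalities hold in $[0,\infty]$.*

*Proof.* It suffices to treat $\lambda>0$ and then let $\lambda\downarrow0$.

For the upper bound, let $u\in\mathcal V$, and let $\gamma\in\mathcal P$ have finite energy in (2.6). Take $\zeta\in C_c^\infty(\mathbb R^d)$ with integral one. For almost every realization, approximate $\zeta u$ in $H^1$ by fields in $C_c^\infty(\Omega)$ supported in a fixed ball. By Theorem 4.1, these also converge in $L^2((\rho^2+\lambda)\,dx)$. Hence

$$
\int_\Omega\zeta u\cdot\nabla\gamma=-\int_\Omega\gamma\,u\cdot\nabla\zeta .
$$

Taking expectations and using $\int\nabla\zeta=0$ gives $\mathbb E[1_\Omega u\cdot\nabla\gamma]=0$. Since $u=0$ almost everywhere on $M$, (C-1) yields

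$$
\mathbb E[\xi\cdot u]=\mathbb E[1_\Omega(\xi+\nabla\gamma)\cdot u]\lesssim\mathbb E\Big[1_\Omega\frac{|\xi+\nabla\gamma|^2}{\rho^2+\lambda}\Big]^{1/2}a_\lambda(u,u)^{1/2}.
$$

Minimizing over $\gamma$ and using (2.5), we get $k_\xi(\lambda)\lesssim\sigma_\xi(\lambda)$.

For the lower bound, equip $\mathcal H$ with the inner product $a_\lambda$, and let $U_0$ represent the functional $u\mapsto\mathbb E[\xi\cdot u]$. By (2.5), $k_\xi(\lambda)$ is the squared norm of the projection of $U_0$ onto $\mathcal V$. Equivalently, it is the squared distance from $U_0$ to $\mathcal V^\perp$.

The space $\mathcal V^\perp$ is the closure of the range of $\operatorname{div}^*$. Thus, for each $\varepsilon>0$, there is a stationary square integrable $q$ for which $U:=U_0-\operatorname{div}^*q$ satisfies

$$
a_\lambda(U,U)\le k_\xi(\lambda)+\varepsilon .
$$

This pair solves (4.1). Theorem 4.2 gives $\sigma_\xi(\lambda)\lesssim k_\xi(\lambda)+\varepsilon$, and we let $\varepsilon\to0$. ∎

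The response to time-harmonic forcing is obtained by continuing $k_\xi$ to imaginary arguments.

**Corollary 4.4.** *For every real $\nu\ne0$, we have $|k_\xi(i\nu)|\simeq\sigma_\xi(|\nu|)$.*

*Proof.* The spectral theorem for the closed form $a_0$ on $\mathcal V$ gives $k_\xi(\lambda)=\int_{[0,\infty)}(t+\lambda)^{-1}\,d\mathfrak m(t)$ with a finite positive measure $\mathfrak m$. Therefore

$$
|k_\xi(i\nu)|\simeq|\operatorname{Re}k_\xi(i\nu)|+|\operatorname{Im}k_\xi(i\nu)|=\int\frac{t+|\nu|}{t^2+\nu^2}\,d\mathfrak m(t)\simeq k_\xi(|\nu|).
$$

Apply Theorem 4.3. ∎

## 5. Applications

### 5.1. Permeability and electrical conduction

Let $\Omega_\ell:=\{x\in\Omega:\rho(x)<1/\ell\}$ be the region where the pore size exceeds $\ell$. Let $e_\xi$ be the electric field in the pore space, that is, the $L^2$ limit of $\xi+\nabla\gamma_j$ along a minimizing sequence for $\Sigma_\xi[1]$.

**Corollary 5.1.** *In every stationary medium,*

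$$
\int_0^\infty\ell\,\Sigma_\xi[1_{\Omega_\ell}]\,d\ell\ \lesssim\ k_\xi(0)\ \lesssim\ \mathbb E\big[1_\Omega\,\rho^{-2}|e_\xi|^2\big].
$$

*Proof.* In $\Omega$ we have

$$
\frac1{\rho^2+\lambda}\ge\frac12\min\{\rho^{-2},\lambda^{-1}\}=\int_0^{\lambda^{-1/2}}\ell\,1_{\Omega_\ell}\,d\ell .
$$

The infimum of an integral is at least the integral of the infima, so

$$
\sigma_\xi(\lambda)\ge\int_0^{\lambda^{-1/2}}\ell\,\Sigma_\xi[1_{\Omega_\ell}]\,d\ell.
$$

Using $\gamma_j$ as trial functions in (2.6) gives $\sigma_\xi(\lambda)\le\mathbb E[1_\Omega|e_\xi|^2/(\rho^2+\lambda)]$. Let $\lambda\downarrow0$ and apply Theorem 4.3. ∎

The left side is at least $\frac12\sup_\ell\ell^2\Sigma_\xi[1_{\Omega_\ell}]$, which has the form proposed in [15]. The right side is the conductivity times a mean squared pore size weighted by electrical dissipation, in the spirit of [14].

### 5.2. Deformation of the microstructure

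Transporting a divergence-free $H^1$ velocity by the Piola transform requires second derivatives of the deformation. The scalar problem needs only first derivatives.

**Corollary 5.2.** *Let $M$ be $\mathbb Z^d$-periodic, and let $\Psi$ be an $L$-bi-Lipschitz map of $\mathbb R^d$ onto itself with $\Psi(x)-x$ periodic. The permeabilities of $M$ and $\Psi(M)$ are comparable for all $\xi$ and all $\lambda\ge0$, with constants depending only on $d$ and $L$.*

*Proof.* Capacities and radii of balls change by bounded factors under $\Psi$. Hence the weight $\rho'$ of $\Psi(M)$ satisfies $C^{-1}\rho\le\rho'\circ\Psi\le C\rho$ with $C=C(d,L)$. The formula

$$
\xi\cdot y+\gamma'(y)=\xi\cdot\Psi^{-1}(y)+\gamma(\Psi^{-1}(y))
$$

defines a bijection between the periodic trial potentials of the two media. It changes the energy in (2.6) by a bounded factor. Apply Theorem 4.3 to both media. ∎

### 5.3. Two examples

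**Example 5.3 (Thick solids).** Suppose that $\operatorname{cap}(M\cap\bar B(y,r))\ge c\,r^{d-2}$ for all $y\in M$ and $r>0$. Then $1/\rho$ is comparable to $\operatorname{dist}(\cdot,M)$, with constants depending on $c$. The scalar coefficient is the squared distance to the solid, as in Poiseuille flow.

**Example 5.4 (Small spheres).** Let $M\subset\mathbb R^3$ consist of the balls of radius $a\ll1$ centred on $\mathbb Z^3$. Then $k_\xi(0)\sim|\xi|^2/(6\pi a)$ by [11], while $\Sigma_\xi[\operatorname{dist}(\cdot,M)^2]\le|\xi|^2$. So the distance cannot replace $1/\rho$ in Theorem 4.3. The capacitary pore size is of order $a^{-1/2}$ in most of the cell, which is the hydrodynamic screening length.

## 6. Conclusions

The permeability of any stationary medium is determined, up to a dimensional factor, by scalar conduction with coefficient $\rho^{-2}$. Replacing the coefficient by $(\rho^2+\lambda)^{-1}$ covers all frequencies. Scalar methods such as truncation, cut-set bounds and changes of variables can therefore be used to estimate Stokes permeability in any geometry.

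Several questions remain. We have not determined the best constants. We have compared cell problems, and have not proved a homogenization theorem for arbitrary media. Finally, Lemma 3.1 uses the linear structure of the Laplacian, so power-law fluids would need a different argument.

## Appendix A. Estimates from potential theory

We first state the two published results used above.

**Theorem A.1 (Alt–Caffarelli–Friedman).** *Let $v$ be continuous and bounded in $B(0,R)\subset\mathbb R^n$, of class $C^1$ near $0$, with $v(0)=0$. If $v^+$ and $v^-$ are subharmonic, then*

$$
|\nabla v(0)|^2\le C(n)\,R^{-2}\,\sup v^+\,\sup v^- .
$$

*Proof.* By [2, Lemma 5.1] and [6, Chapter 12], the function

$$
I(r):=r^{-4}\prod_\pm\int_{B(0,r)}|\nabla v^\pm|^2|x|^{2-n}\,dx
$$

is nondecreasing, and $I(R/2)\le C(n)R^{-4}(\sup v^+)^2(\sup v^-)^2$. Its limit at zero is $c(n)|\nabla v(0)|^4$ with $c(n)>0$. ∎

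**Theorem A.2 (Maz'ya [17, Section 14.1]).** *Let $B$ be a ball of radius $r$. If $v\in C^\infty(\bar B)$ vanishes near a compact set $E\subset\bar B$, then*

$$
\operatorname{cap}(E)\int_Bv^2\lesssim r^d\int_B|\nabla v|^2 .
$$

The last lemma describes the bubble function. Part (iii) is a form of Maz'ya's Wiener-type decay estimate [16].

Let $E:=M\cap\bar Q$, and exhaust $Q\setminus M$ by an increasing sequence of smooth open sets $D_i\Subset Q\setminus M$. Let $\Lambda_i$ be the first Dirichlet eigenvalue of $D_i$. Let $s_i\ge0$ be a first eigenfunction supported on one component, with maximum one, extended by zero.

**Lemma A.3.** *There are $\delta_1,c_1>0$, depending only on $d$, such that if $\operatorname{cap}(E)\le\delta_1$, then the following hold for large $i$.*

*(i) $\Lambda_i\le(d+1)\pi^2/4$.*

*(ii) $\int s_i\gtrsim1$. Moreover, $\liminf_is_i(x)\gtrsim1$ whenever $x\in\Omega$, $|x|\le\frac12$ and $\varphi_E(x)\le\delta_1$.*

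*(iii) $s_i\lesssim e^{-c_1S_0}$ in $\Omega$.*

*Proof.* (i) Choose $\varphi\in C_c^\infty(\mathbb R^d)$ with $0\le\varphi\le1$, $\varphi=1$ near $E$, and $\int|\nabla\varphi|^2\le2\delta_1$. Sobolev's inequality gives $\|\varphi\|_{H^1(Q)}\lesssim\delta_1^{1/2}$. The first eigenfunction of $Q$, multiplied by $1-\varphi$, lies in $H_0^1(Q\setminus M)$ and has Rayleigh quotient $d\pi^2/4+O(\delta_1^{1/2})$. The numbers $\Lambda_i$ decrease to the first eigenvalue of $Q\setminus M$, so (i) holds for small $\delta_1$.

(ii) Write $\mathcal G_D$ for the Dirichlet Green operator of $D$. From $s_i=\Lambda_i\mathcal G_{D_i}s_i$ we get

$$
1=\max s_i\lesssim\sup_x\int|x-y|^{2-d}s_i(y)\,dy .
$$

Since $0\le s_i\le1$, this forces $\int s_i\gtrsim1$. At least half of this mass lies in a fixed compact subset of $Q$. Positivity of the Green function of $Q$ then gives $\mathcal G_Qs_i\ge c(d)>0$ on $\bar B(0,\frac12)$.

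By the maximum principle and $s_i\le1$,

$$
\mathcal G_Qs_i-\mathcal G_{D_i}s_i\le\mathcal G_Q1-\mathcal G_{D_i}1 .
$$

The right side decreases to $\mathcal G_Q1-\mathcal G_{Q\setminus M}1$. With $C:=\max\mathcal G_Q1$, the function $(\mathcal G_Q1-C\varphi_E)^+$ belongs to $H_0^1(Q\setminus M)$ and is a subsolution of $-\Delta v=1$. Hence this limit is at most $C\varphi_E$. It follows that

$$
\liminf_is_i(x)\ge\frac{d\pi^2}{4}\big(c(d)-C\varphi_E(x)\big),
$$

which proves (ii) for small $\delta_1$.

(iii) Fix $y\in\Omega$, and let $\Theta(r):=\max_{\bar B(y,r)}s_i$. For $j\ge0$ put $r:=r_j$, $\theta:=\theta_j(y)$ and $E':=M\cap\bar B(y,r)$. Then

$$
\varphi_{E'}\ge c_d2^{2-d}\theta\ \text{ on }\bar B(y,r),\qquad\varphi_{E'}\le c_d7^{2-d}\theta\le c_d2^{1-d}\theta\ \text{ on }\partial B(y,8r).
$$

In $D_i\cap B(y,8r)$, the maximum principle therefore gives

$$
s_i(x)\le\Theta(8r)\Big(1-\varphi_{E'}(x)+c_d2^{1-d}\theta+\frac{\Lambda_i}{2d}\big(64r^2-|x-y|^2\big)\Big).
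$$

Consequently, with $c,C>0$ depending only on $d$,

$$
\Theta(r_j)\le\Theta(8r_j)\exp\big(-c\,\theta_j(y)+Cr_j^2\big).
$$

Iterate this inequality along a residue class of $j$ modulo $3$ that carries at least one third of $S_0(y)$. Since $\Theta\le1$ and $\sum_{j\ge0}r_j^2<\infty$, we obtain (iii). ∎

## References

[1] G. Allaire, Homogenization of the Stokes flow in a connected porous medium, *Asymptotic Anal.* 2 (1989), 203–222.

[2] H. W. Alt, L. A. Caffarelli and A. Friedman, Variational problems with two phases and their free boundaries, *Trans. Amer. Math. Soc.* 282 (1984), 431–461.

[3] D. N. Arnold, F. Brezzi and M. Fortin, A stable finite element for the Stokes equations, *Calcolo* 21 (1984), 337–344.

[4] M. Avellaneda and S. Torquato, Rigorous link between fluid permeability, electrical conductivity, and relaxation times for transport in porous media, *Phys. Fluids A* 3 (1991), 2529–2540.

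[5] A. Yu. Beliaev and S. M. Kozlov, Darcy equation for random porous media, *Comm. Pure Appl. Math.* 49 (1996), 1–34.

[6] L. Caffarelli and S. Salsa, *A Geometric Approach to Free Boundary Problems*, AMS, 2005.

[7] Y. Chen, R. L. Frank, J. Xiao, D. Yang, W. Yuan and Y. Zhang, Sharp fractional capacitary-distance Hardy inequalities, arXiv:2611.22706.

[8] R. Durán, M. A. Muschietti, E. Russ and P. Tchamitchian, Divergence operator and Poincaré inequalities on arbitrary bounded domains, *Complex Var. Elliptic Equ.* 55 (2010), 795–816.

[9] P. Hadré and R. M. Höfer, Homogenization of the Stokes equations in a domain perforated by a thin truss, arXiv:2610.32804.

[10] T. Hara, Capacitary Hardy inequalities, Dirichlet boundary conditions, and the limit as $p\downarrow1$, arXiv:2611.20397.

[11] H. Hasimoto, On the periodic fundamental solutions of the Stokes equations and their application to viscous flow past a cubic array of spheres, *J. Fluid Mech.* 5 (1959), 317–328.

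[12] R. Jiang, A. Kauranen and P. Koskela, Solvability of the divergence equation implies John via Poincaré inequality, arXiv:1307.1340.

[13] D. L. Johnson, J. Koplik and R. Dashen, Theory of dynamic permeability and tortuosity in fluid-saturated porous media, *J. Fluid Mech.* 176 (1987), 379–402.

[14] D. L. Johnson, J. Koplik and L. M. Schwartz, New pore-size parameter characterizing transport in porous media, *Phys. Rev. Lett.* 57 (1986), 2564–2567.

[15] A. J. Katz and A. H. Thompson, Quantitative prediction of permeability in porous rock, *Phys. Rev. B* 34 (1986), 8179–8181.

[16] V. G. Maz'ya, On the continuity at a boundary point of solutions of quasi-linear elliptic equations, *Vestnik Leningrad. Univ.* 25 (1970), 42–55.

[17] V. G. Maz'ya, *Sobolev Spaces*, 2nd ed., Springer, 2011.

[18] J. Rubinstein and S. Torquato, Flow in random porous media: mathematical formulation, variational principles, and rigorous bounds, *J. Fluid Mech.* 206 (1989), 25–46.

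[19] S. Torquato, Relationship between permeability and diffusion-controlled trapping constant of porous media, *Phys. Rev. Lett.* 64 (1990), 2644–2646.

[20] A. Wannebo, Hardy inequalities, *Proc. Amer. Math. Soc.* 109 (1990), 85–95.
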